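\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mg}{\overline{\mathcal M}_g}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}
\newcommand{\hQ}{\widehat{\mathcal Q}}
\newcommand{\tQ}{\widetilde{\mathcal Q}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Irreducible components of Hurwitz spaces with four branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study degree $d$ covers of $\PP^1$ with four branch points whose ramification types differ from $(2,\ldots,2)$ by a fixed amount. Suppose the genus is at least five, and set aside the hyperelliptic components of strata of quadratic differentials. We prove that, as $d$ grows, all but a vanishing proportion of the primitive covers lie on one irreducible component of the Hurwitz space. As an application, Chen's relation among the slope, the Siegel-Veech constant and the sum of Lyapunov exponents holds in the limit for this single component.
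\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Covers of $\PP^1$ with four branch points move in curves inside $\Mg$. Chen \cite{C} identified the irreducible components of these Hurwitz spaces with the orbits of two explicit operations on quadruples of permutations, and expressed the slope of a component through sums over its orbit \cite[Theorems 1.1, 1.2]{C}. For the covers attached to a stratum of quadratic differentials with odd zeros, he found the limit of the slope of the whole, possibly reducible, Hurwitz space \cite[Theorem 3.7]{C}. His motivation was the least slope of an effective divisor on $\Mg$, whose order of magnitude has since been determined by Bakker and Grushevsky \cite{BG}.

Chen's criterion does not say how many orbits there are, or how large they are. This is the problem of classifying arithmetic Teichm\"uller curves. It was solved in $\mathcal H(2)$ by Hubert and Leli\`evre \cite{HL} in prime degree and by McMullen \cite{M} in general, and in the Prym loci of $\mathcal H(4)$ and $\mathcal H(6)$ by Lanneau and Nguyen \cite{LN1,LN2}. Duryev \cite{D} settled many cases in $\mathcal H(1,1)$. These loci correspond to strata of quadratic differentials of genus at most two and dimension at most five. For the conjectures of Delecroix and Leli\`evre on other strata, cf.\ e.g.\ \cite{JM}. In this paper we treat all strata of quadratic differentials of genus $g\geq 5$, and determine the component of almost every primitive cover. We work over $\CC$.

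Fix four partitions $\mu_1,\ldots,\mu_4$, possibly empty, with no part equal to $2$ and with sums of the same parity. For large $d$ of this parity, let $c_i$ be the conjugacy class $(\mu_i,2,\ldots,2)$ of $S_d$ and put ${\bf c}=(c_1,c_2,c_3,c_4)$. Subtracting $2$ from every part of every $\mu_i$ gives a list $\nu=(d_1,\ldots,d_l)$. We assume that
$$ d_1+\cdots+d_l=4g-4 \ \mbox{ for an integer } g\geq 5, \qquad\mbox{and put } n=2g-2+l. $$
Let $Cov_d({\bf c})$ be the set of quadruples $(\gamma_1,\ldots,\gamma_4)$ with $\gamma_i\in c_i$ and $\gamma_1\gamma_2\gamma_3\gamma_4=id$ that generate a transitive group, up to simultaneous conjugation. It is a fiber of the Hurwitz space $\mathcal H_d({\bf c})\to M_{0,4}$ of genus $g$ covers. An orbit $\OO$ of $\pi_1(M_{0,4})$ on it gives an irreducible component $Z_\OO$ of degree $|\OO|$. The spaces in \cite[Theorem 3.7]{C} are those where $\mu_1$ has odd parts $\geq 3$ and $\mu_2,\mu_3,\mu_4$ are empty.

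Pulling back a quadratic differential with simple poles at the four branch points, we get one whose singularities have orders $d_1,\ldots,d_l$. A cover is \emph{primitive} if its monodromy group is primitive, that is, if it is not a composition of two maps of degree greater than one. It then does not factor through an elliptic curve, so the differential is not a global square and lies in the stratum $\QQ(\nu)$. By Lanneau \cite{L2}, $\QQ(\nu)$ has exactly one non-hyperelliptic component $\QQ$, and a hyperelliptic component can occur only if $l\leq 4$. Let $Cov_d^*({\bf c})$ be the set of primitive covers that lie in $\QQ$.

\begin{theorem}
\label{main}
For all large $d$ of the given parity, there is an orbit $\OO_d\subset Cov_d^*({\bf c})$ such that
$$ |\OO_d|\asymp d^{\,n-1} \quad\mbox{and}\quad |Cov_d^*({\bf c})\setminus\OO_d|=o(d^{\,n-1}). $$
In particular, the proportion of $Cov_d^*({\bf c})$ lying on the irreducible component $Z_{\OO_d}$ tends to $1$.
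\end{theorem}

Let $L_\nu$ be the sum of the non-negative Lyapunov exponents of the rank $g$ Hodge bundle over $\QQ$, and let $c_\nu=\frac{\pi^2}{3}c_{area}(\QQ)$.

\begin{theorem}
\label{slope}
The Teichm\"uller curves $Z_{\OO_d}$ become equidistributed in $\QQ$. If no $\mu_i$ has a part equal to $1$, then their slopes satisfy
$$ \lim_{d\to\infty}s(\overline Z_{\OO_d})=\frac{12c_\nu}{L_\nu}. $$
\end{theorem}

\begin{example}
Let $\mu_1=(3^{16})$ and let the other partitions be empty, so that $\QQ$ is the principal stratum in genus five. Then $Cov_d^*({\bf c})$ consists of the triples of fixed point free involutions that generate a primitive group and have product of type $(3^{16},2,\ldots,2)$, up to conjugation. Their number has order $d^{23}$. Two of them chosen at random lie in the same orbit with probability tending to $1$.
\end{example}

The proof regards a cover as a square-tiled surface. Most such surfaces contain many slit tori. Usually the area of such a torus has only small common factors with the circumferences of the other cylinders parallel to the slit, and then a shear changes the torus and nothing else. We show that these moves connect almost all surfaces with congruent periods. The monodromy group of $\QQ$ then merges the congruence classes.

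Splitting off tori and twisting cylinders of coprime circumferences are ideas from genus two \cite{HL,M}. Monodromy groups have been computed from transvections in related settings in \cite{Ba,G}. The form of Theorem~\ref{main} follows that of the theorem of Bourgain, Gamburd and Sarnak on Markoff triples \cite{BGS}.

\section{Quadratic differentials}

We first construct a model surface in $\QQ$. A surface made of one horizontal cylinder is described by two cyclic words, which list the saddle connections on its top and on its bottom from left to right. A letter occurring in both words is glued by a translation. A letter occurring twice in one word is glued by a half-turn, and we call it a \emph{fold}. Start with
$$ \mbox{top: } \alpha_1\alpha_2\alpha_3\,\beta_1\beta_2\beta_1\beta_2, \qquad \mbox{bottom: } \alpha_3\alpha_2\alpha_1\,\beta_3\beta_4\beta_3\beta_4. $$
This surface has genus four and one singularity. Using new letters, append to the top $g-4$ blocks of the form $\beta\beta'\beta\beta'$, and one block $\beta\beta$ for each $d_j=-1$. The horizontal ribbon graph now has the required univalent vertices and one more vertex, of valence $m=2+\sum_{d_j>0}d_j$.

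Next we expand this vertex into a planar tree. Consider the $m$-gon whose sides are the half-edges at the vertex and whose vertices are the corners between them. An expansion is a dissection of this polygon, and it inserts new letters at the endpoints of the diagonals. The corner inside $\alpha_1\alpha_2$ on top and the corner inside $\alpha_2\alpha_1$ on the bottom are non-adjacent vertices. Triangulate the polygon so that these two vertices meet no diagonal and the dual tree is a path. Then merge consecutive triangles into groups of sizes $d_j>0$. The new vertices have valences $d_j+2$, and the subwords $\alpha_1\alpha_2$ and $\alpha_2\alpha_1$ survive.

Both words contain at least two folds, so we can give the letters distinct lengths such that top and bottom are equally long. An automorphism of the resulting surface preserves every letter. It preserves the top because of $\beta_1$, and is then the identity because of $\alpha_1$. Thus the surface is not in a hyperelliptic component. The folds show that the differential is not a square. Hence the surface lies in $\QQ$, and we call it the \emph{model}.

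Let $\hQ$ be the space of surfaces $X=(C,q)$ in $\QQ$ with labeled singularities $p_1,\ldots,p_l$, where $p_j$ has order $d_j$.

\begin{lemma}
The space $\hQ$ is connected.
\end{lemma}

\begin{proof}
It suffices to exchange two labels of equal order, say $p_1$ and $p_2$. Take the model for $(2d_1,d_3,\ldots,d_l)$. If $d_1=-1$, the double pole is obtained by replacing two blocks $\beta\beta$ with one letter bounding a half-infinite cylinder. In the space of smooth curves with $l$ not necessarily distinct points, the locus $\sum d_jp_j\sim 2K$ is locally defined by $g$ equations. The strata defined by such equations are smooth schemes of codimension $g$ away from squares of holomorphic differentials \cite{S}. So at the model the equations are independent even on the diagonal $p_1=p_2$. The locus is therefore smooth there and meets the diagonal in a divisor. The complement of this divisor in a small symmetric neighborhood is connected, lies over $\QQ/\CC^*$, and is preserved by exchanging $p_1$ and $p_2$.
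\end{proof}

Let $\tQ$ be the orbifold universal cover of $\hQ$. Let $(\tilde C,\omega)$ be the canonical double cover of $X$, with involution $\iota$, and let $\tilde\Sigma$ be the preimage of the singularities. The anti-invariant part $V$ of $H^1(\tilde C,\tilde\Sigma;\ZZ)$ is a lattice of rank $n$. Writing $[\omega]=x+\sqrt{-1}\,y$ gives local coordinates $(x,y)\in V_\RR^2$ on $\tQ$. The area of $X$ is given by the alternating, possibly degenerate, form
$$ \pr xy=\frac12\int_{\tilde C}x\wedge y. $$
A closed curve $c$ that avoids the singularities and has a closed lift $\tilde c$ defines a class $[c]\in V$ dual to $\tilde c-\iota\tilde c$, with $\pr v{[c]}=v(\tilde c)$. The number $\pr{[c]}{[c']}$ has the parity of the intersection number of $c$ and $c'$.

On the model, a class in $V$ is given by its values on the letters and on one segment crossing the cylinder. The only relation is that the sums over the two words agree. The class $v_0$ of the core curve is $0$ on the letters and $\pm1$ on the crossing, and $\pr v{v_0}$ is the sum of $v$ over the top word. Call $v\in V$ \emph{elementary} if it is $1$ on one translation letter, or on one top fold and one bottom fold, and $0$ on the other letters. The value on the crossing is arbitrary. Together with $v_0$, the elementary classes generate $V$.

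\begin{lemma}
\label{elementary}
Every elementary class is, up to sign, the class of a cylinder on some surface in $\tQ$. The form $\pr{\ }{\ }$ is integral on $V$, and has rank at least $8$ modulo every prime.
\end{lemma}

\begin{proof}
For $v$ elementary, the degenerate model with $(x,y)=(v,v_0)$ is a torus made of one unit square or a pillowcase made of two. Its vertical direction is one cylinder of height one, whose core avoids the vertices and has class $\pm v$. The cylinder persists when the other letters get small positive lengths. So $V$ is generated by classes of curves, which gives integrality. Finally, the linear holonomy on the complement of a disk containing all $p_j$ is a character of order at most two. It is therefore trivial on $g-1\geq 4$ disjoint handles, and these span a unimodular sublattice of $V$.
\end{proof}

Regard $\PP^1$ as the pillowcase $\RR^2/(2\ZZ^2\rtimes\pm1)$, made of two unit squares, with corners indexed by $(\ZZ/2)^2$. A cover of degree $d$ has area
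$$ N=2d. $$
Since $M_{0,4}=\mathbb H/\Gamma(2)$, the orbits in Theorem~\ref{main} are those of the level two subgroup $\Gamma(2)\subset\SL(2,\ZZ)$ acting on flat surfaces. From now on, \emph{orbit} means $\Gamma(2)$-orbit in $\hQ$.

Assign to each $p_j$ a corner $\epsilon_j\in(\ZZ/2)^2$ in accordance with $\mu_1,\ldots,\mu_4$. A \emph{cover} will mean a point of $\hQ$ that covers the pillowcase with $p_j$ over $\epsilon_j$. Forgetting the labels is boundedly many to one, so it suffices to prove Theorem~\ref{main} for these.

\begin{lemma}
\label{lattice}
There are $x_0,y_0\in V$ such that the covers are exactly the surfaces with $x\in x_0+2V$ and $y\in y_0+2V$. The classes $x_0,y_0$ pair evenly with $V$, and $N\equiv\pr{x_0}{y_0}\pmod 4$.
\end{lemma}

\begin{proof}
Using a triangulation, we see that $X$ is a cover if and only if every saddle connection from $p_i$ to $p_j$ has holonomy in $\ZZ^2$ congruent to $\epsilon_i+\epsilon_j$. The covering map is then unique. Let $c$ bound a disk containing exactly those $p_j$ for which the first coordinate of $\epsilon_j$ is odd. The sum of their orders is even, so $c$ has a closed lift. Take $x_0=[c]$, and define $y_0$ in the same way from the second coordinate. These classes have the required parities on saddle connections. They pair evenly with $V$ because the curves separate. Hence $\pr xy$ is constant modulo $4$ on the two cosets. Covers exist, since an open cone meets these cosets, and their degrees have the parity of $d$. The congruence follows.
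\end{proof}

The absolute periods of $\omega$ form the group $\Lambda=\{(\pr xv,\pr yv):v\in V\}$. For a cover we have $\Lambda\subset2\ZZ^2$, and we call the cover \emph{reduced} if equality holds.

\begin{lemma}
\label{reduced}
A primitive cover is reduced. The reduced covers that are not primitive lie in a closed, nowhere dense, $\mathrm{GL}^+(2,\RR)$-invariant subset of $\hQ$ that does not depend on $d$.
\end{lemma}

\begin{proof}
A cover factors through the quotient of $\RR^2/\Lambda$ by an involution, and this rational curve has degree $[2\ZZ^2:\Lambda]$ over the pillowcase. This gives the first claim. Suppose a reduced cover factors nontrivially through $(C',q')$. Since $q$ is not a square, $(C',q')$ is not a flat torus. Since the cover is reduced, $(C',q')$ is not a pillowcase. So $q'$ has a zero. All its preimages are zeros of $q$, which bounds the degree of $C\to C'$ in terms of $\nu$. Thus $X$ lies in one of finitely many algebraic loci of covers. By \cite{L1}, such a locus has full dimension only in a hyperelliptic component.
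\end{proof}

\section{Monodromy}

Let $G\subset\mathrm{GL}(V)$ be the monodromy group of $\hQ$. Put $\tw_v(u)=u+\pr uv v$. If $v$ is the class of a cylinder, a full twist of that cylinder shows that $\tw_v\in G$. Call $v$ \emph{unimodular} if $\pr vV=\ZZ$, and let $G_0$ be generated by the $\tw_v$ with $v$ unimodular.

We use the following result of Janssen \cite[Theorems 2.5, 2.9]{J}. Suppose $\Delta\subset V$ generates $V$, contains two vectors with pairing $1$, and is one orbit of the group $G_\Delta$ generated by the $\tw_v$, $v\in\Delta$. Then $\Delta$ contains every unimodular vector congruent modulo $2V$ to an element of $\Delta$. Moreover, $G_\Delta$ has finite index in the group of isometries of $V$ that are the identity on the radical.

\begin{theorem}
\label{monodromy}
We have $G_0\subset G$, and $G_0$ has finite index in the group of isometries of $V$ that are the identity on the radical.
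\end{theorem}

\begin{proof}
Among $v_0$ and the elementary classes, join two if their pairing is $\pm1$. Let $\mathcal S$ be the connected component of $v_0$. It contains an elementary class $u$ for $\alpha_1$, as $\pr u{v_0}=1$. For every elementary $v$, some $v+kv_0$ has pairing $1$ with $u$. So $\mathcal S$ generates $V$.

Let $v,v'$ be elementary classes for $(\beta_1,\beta_3)$ and $(\beta_2,\beta_3)$. Modulo $2$ and the core curve, the curve of $v$ is homologous to the sum of two chords, which join the two copies of $\beta_1$ and of $\beta_3$ along the boundary of the cylinder. The same holds for $v'$ with $\beta_2$ in place of $\beta_1$. Since $\beta_1,\beta_2$ are interlaced, $\pr v{v'}$ is odd. From
$$ \pr{v+kv_0}{v'+k'v_0}=\pr v{v'}+2k'-2k $$
we see that all these classes lie in one component, which must be $\mathcal S$. In particular $v_0$, $v$ and $v+v_0$ belong to $\mathcal S$, and their pairings are even.

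Two vectors with pairing $\pm1$ lie in one orbit of the group generated by their twists. So the orbit $\Delta$ of $v_0$ under the twists in $\mathcal S$ contains $\mathcal S$ and satisfies Janssen's hypotheses, and $G_\Delta\subset G$. It remains to show that the image $\bar\Delta$ in $V/2V$ contains all vectors outside the radical. Note that if two elements of $\bar\Delta$ have pairing $1$, their sum lies in $\bar\Delta$. Call a subspace $U$ \emph{full} if the form has rank at least $4$ on $U$ and $U\setminus\rad U\subset\bar\Delta$.

We have found an isotropic plane whose three nonzero vectors are in $\bar\Delta$, and hence not in the radical. As $\bar\Delta$ spans, this plane has a basis $u_1,u_2$ dual to some $e_1,e_2\in\bar\Delta$. Since $e_2+u_1=(e_2+u_2)+(u_1+u_2)\in\bar\Delta$, we may assume $\pr{e_1}{e_2}=0$. The twists act transitively on the nonzero vectors of each of the two orthogonal planes spanned by $u_i,e_i$, and $u_1+u_2\in\bar\Delta$. So the sum of these planes is full.

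Let $U\neq V/2V$ be full. It does not contain the orbit $\bar\Delta$, so it is not $G_\Delta$-invariant. Hence some $e\in\bar\Delta\setminus U$ is not orthogonal to $U$. Suppose $z,z'\in e+U$ define distinct nonzero functionals on $U$. A quarter of all $z''\in e+U$ satisfy $\pr z{z''}=\pr{z'}{z''}=1$, while at most an eighth have $z+z''$ or $z'+z''$ in $\rad U$. Passing through a suitable $z''$, we find that $z\in\bar\Delta$ implies $z'\in\bar\Delta$. At least $15$ nonzero functionals occur, so $\bar\Delta$ contains every element of $e+U$ that is not orthogonal to $U$. Finally, if $u\in\rad U$ and $\pr ue=1$, then $u=e+(e+u)\in\bar\Delta$. Thus the span of $U$ and $e$ is full, and we finish by induction.
\end{proof}

Let $2r\geq8$ be the rank of the form. Then $G_0$ is a Zariski dense lattice in $\mathrm{Sp}(2r,\RR)\ltimes(\RR^{2r})^{n-2r}$. In particular it has Kazhdan's property (T), cf.\ \cite[\S\S1.5, 1.7]{BHV}.

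From now on $N\to\infty$, and we put
$$ P=\Big\lfloor\frac{\log N}{\log\log N}\Big\rfloor,\qquad M_0=\operatorname{lcm}(1,\ldots,P), $$
$$ M_1=M_0^n,\qquad M_2=M_1M_0^2,\qquad M_3=M_2M_0^2. $$
All these numbers are $N^{o(1)}$. A \emph{residue} is a pair $(x\bmod M_2V,\ y\bmod M_3V)$ with
$$ x\in x_0+2V,\qquad y\in y_0+2V,\qquad \pr xy\equiv N \pmod{2M_2}, $$
such that the functionals $\pr{x/2}{\cdot}$ and $\pr{y/2}{\cdot}$ are linearly independent modulo every prime $p\leq P$. These conditions depend only on $(x,y)$ modulo $M_2V$. Every reduced cover of area $N$ in $\tQ$ belongs to a residue.

\begin{lemma}
\label{transitive}
The number of residues is $\asymp M_2^{n-1}M_3^n$, and $G_0$ permutes them transitively.
\end{lemma}

\begin{proof}
By Lemma~\ref{elementary}, $\pr{y/2}{\cdot}$ vanishes modulo $p$ for a proportion at most $p^{-8}$ of the $y$. Suppose it vanishes modulo no $p\leq P$, and write $x=x_0+2u$. By Lemma~\ref{lattice}, the congruence on $\pr xy$ prescribes $\pr u{y/2}$ modulo $M_2/2$, so it has $(M_2/2)^{n-1}$ solutions. The two functionals are dependent modulo $p$ for a proportion at most $p^{-6}$ of them. The Chinese remainder theorem gives the count.

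The twists preserve the set of residues. Let $p\leq P$ and $V_p=V\otimes\ZZ_p$. Every $v\in V_p$ with $\pr v{V_p}=\ZZ_p$ is a $p$-adic limit of unimodular vectors of $V$. Indeed, approximate $v$ so that the two coordinates in a fixed unimodular plane have no common prime factor other than $p$. Choosing exponents by the Chinese remainder theorem, we may thus work at one prime and use $\tw_v^\lambda$ for all $\lambda\in\ZZ_p$ and all unimodular $v\in V_p$. Lift two residues to pairs $(2\xi,2\eta)$ and $(2\xi',2\eta')$ in $V_p^2$ with pairing exactly $N$.

Let $U\subset V_p$ be a direct summand of corank at most one. Let $z,z'\in\frac12V_p$ pair integrally with $V_p$ and define functionals on $U$ that are nonzero modulo $p$, with $z'-z\in U$. We claim that twists in vectors of $U$ take $z$ to $z'$. If $z'-z$ is unimodular and $\pr z{z'}$ is a unit, a power of $\tw_{z'-z}$ does it. Next suppose that the two functionals are independent modulo $p$. Then $\pr z{z''}$ and $\pr{z'}{z''}$ are units for at least a quarter of the $z''\in z+U$. On the other hand, $z''-z$ or $z''-z'$ fails to be unimodular for a proportion at most $2p^{-7}$. So two steps suffice. If the functionals are proportional, pass through a third point whose functional is independent of them. One exists because the form has rank at least $6$ on $U/pU$.

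Apply the claim with $U=V_p$ to arrange $\eta=\eta'$. Then apply it with $U=\eta^\perp$ to take $\xi$ to $\xi'$ while fixing $\eta$.
\end{proof}

\section{Slit tori}

A \emph{slit torus} $T\subset X$ is a subsurface bounded by two saddle connections whose interior is isometric to the complement of an embedded segment in a flat torus $\RR^2/L$. The two saddle connections have the same holonomy $s$, and $T$ persists under small deformations of $X$. The model contains a slit torus, namely the parallelogram between $\alpha_1\alpha_2$ and $\alpha_2\alpha_1$.

A basis of $H_1(T)$ gives classes $A,B\in V$ with $\pr AB=1$. They span a plane $H$, and $V=H\oplus H^\perp$. Classes in $H$ vanish on all saddle connections outside the interior of $T$. Therefore, in a small chart, the $H^\perp$-components of $(x,y)$ determine $s$ and the complement of $T$, while the $H$-components give a basis of $L$.

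Let $\UU\subset\hQ$ be the set of surfaces for which the bivectors $A\wedge B$ of all slit tori span $\bigwedge^2V_\RR$.

\begin{lemma}
\label{span}
The set $\UU$ is open and has full measure, and its preimage $\widetilde\UU\subset\tQ$ is connected.
\end{lemma}

\begin{proof}
Let $\UU'$ be the set where the span of the bivectors has the largest dimension. It is open and $\mathrm{GL}^+(2,\RR)$-invariant. By Eskin, Mirzakhani and Mohammadi \cite[\S2]{EMM}, applied to the double covers, a closed invariant set is a finite union of affine invariant submanifolds. So the complement of $\UU'$ has real codimension at least two, and the preimage of $\UU'$ in $\tQ$ is connected. The span is locally constant there, hence constant and $G$-invariant. It is nonzero because of the model. The Zariski closure of $G_0$ is transitive on real pairs with $\pr AB=1$, and their bivectors span $\bigwedge^2V_\RR$. Thus $\UU'=\UU$.
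\end{proof}

An \emph{integral point} is a point of $\tQ$ with $x,y\in V$ and area $N$. Put $R=\lfloor N^{1/5}\rfloor$. The \emph{normalization} of an integral point is its image under $\operatorname{diag}(R/N,1/R)$, which has area one and coordinates $(Rx/N,\,y/R)$. We say that an integral point \emph{lies over} a set if its normalization belongs to that set.

Fix a small, relatively compact chart $\Omega\subset\tQ$ on which a slit torus $T$ persists, and take an integral point over $\Omega$. Change the basis of $\ZZ^2$, in a way depending only on $s$, so that $s=(\lambda,0)$ with $\lambda>0$. Then $L$ has a basis $(w,0),(t,h)$ with $w,h>0$, and $T$ is one horizontal cylinder of area $a=wh$. Let $w_i,h_i$ for $1\leq i\leq k$ be the circumferences and heights of the other horizontal cylinders.

For a given cylinder diagram, the twists and the lengths of the horizontal saddle connections parameterize $V_\RR$. So the lengths vary in a space of dimension $n-k-1$. The length $w-\lambda$ occurs only in $T$ and is unconstrained. Omitting it and fixing $\lambda$, we are left with an affine lattice $\mathcal A$ of length vectors, of rank $n-k-3$. In particular $k\leq n-3$.

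Call the point \emph{good for $T$} if $h\leq P$ and $\gcd(a,w_i)$ divides $M_0$ for all $i$.

\begin{lemma}
\label{move}
(1) Two points over $\Omega$ that are good for $T$ and differ by an element of $(M_1H)^2$ lie in the same orbit.

\noindent (2) A point that is good for $T$ and belongs to a residue is a reduced cover.
\end{lemma}

\begin{proof}
(1) The two surfaces have the same slit, the same complement of $T$ and the same $a$. Their lattices $L,L'$ have bases that are congruent modulo $M_1$. Since $h,h'$ divide $M_1$, we get $h=h'$ and $w=w'$.

Let $K=2w_1\cdots w_k$. The horizontal shear by $K$ lies in $\Gamma(2)$, acts by full twists on the complement of $T$, and replaces $t$ by $t+Kh$. It is thus enough to prove $t\equiv t'$ modulo $e=\gcd(Kh,w)$. Now $e$ divides $2h\prod\gcd(a,w_i)$, so $eh$ divides $M_0^{k+3}$, and hence $M_1$. Some vector $j(t',h)+j'(w,0)$ of $L'$ is congruent to $(t,h)$ modulo $M_1$. The second coordinate gives $j\equiv1\pmod e$, and the first gives $t\equiv t'\pmod e$.

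(2) Suppose that a prime $p$ divides $[2\ZZ^2:\Lambda]$. Then $p>P$, and $\Lambda$ lies in a line modulo $p$. This line contains $(t,h)$, so it is not horizontal. Since $(w,0)$ and $(w_1,0)$ belong to $\Lambda$, the prime $p$ divides $\gcd(a,w_1)$, a contradiction.
\end{proof}

\begin{lemma}
\label{good}
All but $o(N^{n-1})$ integral points over $\Omega$ are good for $T$.
\end{lemma}

\begin{proof}
Only boundedly many points over $\Omega$ give the same surface, so we may count surfaces. We fix large constants $D,D'$ and a small constant $\varepsilon$, in this order.

First we discard the points with $h>D$. There are $O(N^{n-2})$ choices for the $H^\perp$-components $(x',y')$, and they determine $s$ and $a=N-\pr{x'}{y'}$. For each $h$ dividing $a$ there are at most $N/h$ lattices $L$. By Lemma~\ref{elementary}, $H^\perp$ splits off a unimodular plane. So in suitable coordinates $\pr{x'}{y'}$ is $x_1y_2$ plus terms not involving $x_1$. Let $\tau$ be the divisor function and let $h\leq R$. Given the other coordinates, $h$ divides $a$ for a proportion $O(\gcd(y_2,h)/h)$ of the $x_1$. The average of this over $y_2$ is $O(\tau(h)/h)$. For the larger $h$ we use $\sum_{h\mid a,\,h>R}1/h\leq\tau(a)/R=o(1)$. So we discard
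$$ O\Big(\sum_{h>D}\frac{\tau(h)}{h^2}+o(1)\Big)N^{n-1} $$
points.

A remaining point is determined by three pieces of data. The vector $s$ lies in a rectangle with sides $O(N/R)$ and $O(R)$, which gives $O(N)$ choices. The complement of $T$ is given by one of finitely many diagrams, a point of $\mathcal A$ of size $O(N)$, and the heights and twists of $k$ cylinders. Each cylinder has at most $N$ pairs of height and twist, since $h_iw_i\leq N$. This gives $O(N^{n-3})$ choices. Then $a$ is known, and there are at most $DN$ choices for $L$.

The condition $\lambda>D'$ holds for $O(N/D'+N/R)$ vectors $s$. We discard the corresponding $O(D/D'+o(1))N^{n-1}$ points, and fix $\lambda\leq D'$ and the diagram. Call a cylinder \emph{short} if $w_i$ is constant on $\mathcal A$, and \emph{long} otherwise. For a short cylinder, $w_i$ is proportional to $\lambda$. It is thus bounded and divides $M_0$. We discard the $O(D\varepsilon+o(1))N^{n-1}$ points that have a long cylinder with $w_i\leq\varepsilon N$. The heights of the long cylinders are then at most $1/\varepsilon$, and we fix them. From here on, implied constants depend on $D,D',\varepsilon$.

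The remaining parameters are the point of $\mathcal A$ and the heights of the short cylinders. They range over a box of side $O(N)$. There are $O(N)$ twists for each long cylinder and $O(1)$ for each short one. It therefore suffices to prove, for a long cylinder $i$, that $\gcd(a,w_i)\nmid M_0$ on a proportion $o(1)$ of this box.

Both $w_i$ and $a=N-\sum h_jw_j$ are affine functions of the parameters with bounded linear parts. Their constant terms are $O(1)$ and $N+O(1)$. Choose a lattice direction in $\mathcal A$ along which one step changes $w_i$ by $b\neq0$ and $a$ by $b'$. Then $N'=ba-b'w_i$ is $O(N)$ and is constant on lines in this direction. Its constant term is nonzero, so it vanishes on a proportion $O(1/N)$ of the box.

Consider a line with $N'\neq0$. If $\gcd(a,w_i)\nmid M_0$, some prime power $p^j>P$ divides both $N'$ and $w_i$. The number of such points on the line is
$$ O\Big(N\sum_{p^j\mid N',\ p^j>P}p^{-j}\Big). $$
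The terms with $j\geq2$ are bounded by the tail of a convergent series. The primes between $P$ and $\log N$ contribute $o(1)$ by Mertens' theorem. The number $N'$ has $O(\log N/\log\log N)$ prime factors larger than $\log N$, and they also contribute $o(1)$. So the line has $o(N)$ such points.

Since the discarded points can be made an arbitrarily small multiple of $N^{n-1}$, the lemma follows.
\end{proof}

\section{Irreducible components}

We begin by counting covers. Fix a norm on $V_\RR$ and work over a compact subset of $\tQ$. Suppose $\pr yV=2\ZZ$, as is the case for a reduced cover. Then the lattice $y^\perp\subset V$ has covolume $\asymp R$ and covering radius $O(R)$. If $(\rho,y)$ belongs to a residue, the $x\equiv\rho\pmod{M_2V}$ with $\pr xy=N$ form a nonempty coset of $M_2y^\perp$. Since $M_2R=o(N/R)$, the number of them in a ball of radius $\asymp N/R$ in this hyperplane is
\begin{equation}
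\label{fiber}
\asymp W_0,\qquad\mbox{where } W_0=\frac1R\Big(\frac{N}{RM_2}\Big)^{n-1}.
\end{equation}
In the same way, the number of reduced covers over a ball of fixed small radius $\varepsilon$ is
\begin{equation}
\label{upper}
O(\varepsilon^{2n-1}N^{n-1})
\end{equation}
for large $N$. Put $W=W_0(R/M_3)^n$. By Lemma~\ref{transitive} there are $\asymp N^{n-1}/W$ residues. ``Almost all residues'' will mean all but a proportion $o(1)$.

\begin{lemma}
\label{count}
Let $\mathcal B$ be a nonempty, relatively compact open subset of the area one locus of $\tQ$. Every residue contains $O(W)$ reduced covers over $\mathcal B$. There is $c>0$ such that almost all residues contain at least $cW$ of them.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{fiber}. For the lower bound, shrink $\mathcal B$ so that a slit torus persists on it. If $y$ occurs in a residue and $\pr yV\neq2\ZZ$, then the nonzero $H$-component of $y$ is divisible by an integer larger than $P$. There are $O(R^n/P)$ such $y$, each occurring in $O(M_2^{n-1})$ residues. So by \eqref{fiber}, almost all residues contain at least $2cW$ integral points over $\mathcal B$, for some $c>0$. By Lemmas~\ref{move}(2) and \ref{good}, only $o(N^{n-1})$ of all these points are not reduced covers.
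\end{proof}

The next observation will be used twice.

\begin{lemma}
\label{average}
Let $S_1,S_2,\ldots$ be disjoint colored subsets of an abelian group, each with at least $cK$ elements, such that all differences within any $S_i$ lie in one set of $K$ elements. Suppose that, for each $u$, at most $E$ elements $z$ have $z$ and $z+u$ in the same $S_i$ with different colors. Then deleting at most $E/c$ elements in total makes every $S_i$ monochromatic.
\end{lemma}

\begin{proof}
There are at most $EK$ ordered pairs of different colors within the $S_i$. If $m_i$ elements of $S_i$ do not have its most frequent color, then $S_i$ contains at least $m_i|S_i|$ such pairs.
\end{proof}

The main step is that the orbit is almost determined by the residue.

\begin{theorem}
\label{local}
Every area one point of $\widetilde\UU$ has a neighborhood $\mathcal B$ with the following property. There are maps $F=F_N$ from residues to orbits such that all but $o(N^{n-1})$ reduced covers over $\mathcal B$ lie in the orbit that $F$ assigns to their residue.
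\end{theorem}

\begin{proof}
Let the point have coordinates $(\xi,\eta)$. Choose slit tori $T_1,\ldots,T_m$ whose bivectors $A_j\wedge B_j$ form a basis of $\bigwedge^2V_\RR$, and a chart $\Omega$ on which they persist. The bivectors generate a subgroup of finite index in $\bigwedge^2V$, and some $n$ of the vectors $A_j,B_j$ generate a subgroup of finite index in $V$. For large $N$ both indices divide $M_0$. We call a point good if it is good for all $T_j$.

Let $y_j$ be the $H_j$-component of $y$, and $\gcd(y_j)$ the largest integer dividing it. We have $|y_j|\asymp R$, because $T_j$ has area $\asymp N$.

Fix a small $\varepsilon>0$ and a much smaller $\varepsilon'>0$. Consider the pairs $(\rho,y)\in V/M_2V\times V$ that belong to a residue and have $|y/R-\eta|<\varepsilon'$. When $\pr yV=2\ZZ$, put
$$ S(\rho,y)=\{x\equiv\rho \bmod M_2V\ :\ \pr xy=N,\ |Rx/N-\xi|<\varepsilon\}. $$
This set has $\asymp W_0$ elements by \eqref{fiber}.

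\emph{Step 1. Moving $x$.} Fix $y$ with $\pr yV=2\ZZ$. We claim that each $u\in M_2y^\perp$ can be written as
\begin{equation}
\label{steps}
u=\sum_{j=1}^mt_jy_j,\qquad t_j\in M_1\ZZ,\qquad |t_jy_j|=O(|u|+M_2R^3).
\end{equation}
The linear map $v\wedge v'\mapsto\pr y{v'}v-\pr yv v'$ sends $A_j\wedge B_j$ to $y_j$. It sends $(u\wedge v)/\pr yv$ to $u$ whenever $\pr yv\neq0$. Taking for $v$ a unit vector with $|\pr yv|\asymp R$, we get real coefficients $t_j=O(|u|/R)$. Round them to multiples of $M_2$. As $y_j\in y^\perp$, the remainder lies in $M_2y^\perp$, and it has size $O(M_2R)$. Treat the remainder in the same way, using $v\in V$ with $\pr yv=2$ and $|v|=O(R)$. Its coefficients lie in $M_1\ZZ$ and are $O(M_2R^2)$. This proves \eqref{steps}.

Note that $M_2R^3=o(N/R)$. Fix one expression \eqref{steps} for each $u$. If $x$ and $x+u$ lie in some $S(\rho,y)$, the $m+1$ integral points $(x+\sum_{j\leq i}t_jy_j,\ y)$ lie over $\Omega$, provided $\varepsilon$ is small. If they are all good, they lie in one orbit by Lemma~\ref{move}. Let $E(y)$ be the number of points over $\Omega$ with this $y$ that are not good. For fixed $u$, at most $(m+1)E(y)$ values of $x$ give a chain through such a point.

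Apply Lemma~\ref{average} to the sets $S(\rho,y)$, colored by orbits, and sum over $y$ using Lemma~\ref{good}. We obtain orbits $F(\rho,y)$ with the following property. Call $x\in S(\rho,y)$ \emph{regular} if $(x,y)$ is good and lies in $F(\rho,y)$. Then the total number of non-regular elements in all the $S(\rho,y)$ is $o(N^{n-1})$.

\emph{Step 2. Moving $y$ within one plane.} Let $\theta>0$ be a small constant. Call $(\rho,y)$ \emph{poor} if some $\gcd(y_j)$ exceeds $P$. Otherwise $\pr yV=2\ZZ$, and we call the pair poor if $S(\rho,y)$ has more than $\theta W_0$ non-regular elements. The first condition holds for $O(R^n/P)$ vectors $y$. So the number of poor pairs is $o(M_2^{n-1}R^n)$. We claim that if neither $(\rho,y)$ nor $(\rho,y')$ is poor, then
\begin{equation}
\label{ymove}
y'-y\in M_2M_0H_j\quad\mbox{implies}\quad F(\rho,y)=F(\rho,y').
\end{equation}

The numbers $\gcd(y_j)$ and $\gcd(y'_j)$ divide $M_0$, and $y_j\equiv y_j'$ modulo $M_0$. So they have the same value $b$. Partition $S(\rho,y)$ according to the $H_j^\perp$-component of $x$. Each part lies in a progression with difference $M_2y_j/b$, so it has $O(J)$ elements, where $J=bN/(M_2R^2)\to\infty$. For small $\theta$, there are $\gg W_0$ regular $x$ with $|Rx/N-\xi|<\varepsilon/2$. They lie in $\gg W_0/J$ parts.

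For such an $x$, we look for $u\in M_2H_j$ with $\pr{x+u}{y'}=N$, that is,
$$ \pr u{y'}=-\pr x{y'-y}. $$
The right side is divisible by $M_2M_0$, and $\pr{M_2H_j}{y'}=M_2b\ZZ$. So the solutions form a progression with difference $M_2y_j'/b$. The right side is $O(\varepsilon'N)$, so the line containing this progression passes within $O(\varepsilon'N/R)$ of the origin. Hence $\gg J$ solutions have $x+u\in S(\rho,y')$.

Different parts give different points. We obtain $\gg W_0$ elements of $S(\rho,y')$, with an implied constant independent of $\theta$. For small $\theta$, one of them, say $x+u$, is regular. By Lemma~\ref{move}, $(x,y)$ and $(x+u,y')$ lie in the same orbit. This proves \eqref{ymove}.

\emph{Step 3. Moving $y$ freely.} Every $u\in M_3V$ is a sum of vectors $u_j\in M_2M_0H_j$ of size $O(|u|)$. Fix one such expression for each $u$. For each residue, take the set of its pairs $(\rho,y)$ with $|y/R-\eta|<\varepsilon''$, where $\varepsilon''$ is much smaller than $\varepsilon'$. These sets have $\asymp(R/M_3)^n$ elements. Color them by $F(\rho,y)$, chosen arbitrarily where it is undefined.

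By \eqref{ymove}, the pairs $(\rho,y)$ and $(\rho,y+u)$ have the same color unless one of the pairs $(\rho,y+\sum_{j\leq i}u_j)$ is poor. For fixed $u$, this happens $o(M_2^{n-1}R^n)$ times. By Lemma~\ref{average}, $F(\rho,y)$ depends only on the residue once we delete $o(M_2^{n-1}R^n)$ pairs. The deleted pairs account for $o(M_2^{n-1}R^nW_0)=o(N^{n-1})$ reduced covers.
\end{proof}

To control the non-compact part of the stratum, we need one more count.

\begin{lemma}
\label{thin}
The number of integral surfaces of area $N$ in $\hQ$ with a horizontal saddle connection shorter than $N/R$ is $o(N^{n-1})$.
\end{lemma}

\begin{proof}
Fix a horizontal diagram with $k$ cylinders, a saddle connection $\sigma$ in it, and the heights $h_i\leq N$. The classes of the core curves are independent and span an isotropic subspace. So the vector $\ell$ of lengths lies in a space of dimension $n-k\geq r\geq4$. For each $\ell$ there are $\prod w_i\leq N^k/\prod h_i$ twists.

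If the functionals $\sum h_iw_i(\ell)$ and $\ell(\sigma)$ are independent, there are $O(N^{n-k-1}/R)$ choices of $\ell$. If they are proportional, then $\ell(\sigma)$ is positive on every nonzero, non-negative length vector. Hence $|\ell|=O(\ell(\sigma))=O(N/R)$, with a constant depending only on the diagram, and the same bound holds. Summing over the heights gives $O(N^{n-1}(\log N)^k/R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If two neighborhoods from Theorem~\ref{local} meet, their maps $F$ agree on almost all residues, by Lemma~\ref{count} applied to the intersection. Since $\widetilde\UU$ is connected, the maps $F$ from one fixed neighborhood work over every compact subset of the area one locus of $\widetilde\UU$. A deck transformation does not change the orbit of a point. So for each fixed $\gamma\in G_0\subset G$, we have $F\circ\gamma=F$ on almost all residues.

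Let $G_0$ act on $\ell^2(\{\mbox{residues}\}\times\{\mbox{orbits}\})$ through the first factor, and let $\phi$ be the unit vector proportional to the indicator function of the graph of $F$. We have shown that $\|\gamma\phi-\phi\|\to0$ for each $\gamma\in G_0$. By property (T), the norm of the projection of $\phi$ to the invariant vectors tends to $1$. By Lemma~\ref{transitive}, the square of this norm is $\sum_\OO f_\OO^2$, where $f_\OO$ is the proportion of residues sent to $\OO$. Hence $F$ takes a single value $\OO_d$ on almost all residues.

By Lemma~\ref{count}, $\OO_d$ consists of $\gg N^{n-1}$ reduced covers. For large $d$, their normalizations meet any given nonempty open set of area one surfaces. By Lemma~\ref{reduced}, and since primitivity is constant along an orbit, these covers are primitive.

Let $\mathcal E$ be the set of reduced covers of area $N$ outside $\OO_d$. It has $o(N^{n-1})$ points over any compact subset of $\UU$. The complement of $\UU$ is closed and has measure zero, so by \eqref{upper} the same is true over any compact subset of $\hQ$.

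We now use the theorem of Minsky and Weiss \cite[Theorem 6.3]{MW}. It gives constants $C_0,\alpha,\rho_0>0$ with the following property. Suppose every saddle connection of an area one surface attains length at least $\rho\leq\rho_0$ on some fixed time interval of the horocycle flow. Then there is a saddle connection shorter than $\varepsilon$ during a proportion at most $C_0(\varepsilon/\rho)^\alpha$ of that interval.

Take a cover with no horizontal saddle connection shorter than $N/R$. Its normalization has a periodic horocycle orbit, and it satisfies the hypothesis with $\rho=\min(1,\rho_0)$ on all long intervals. The matrix $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)\in\Gamma(2)$ acts on normalizations as the horocycle flow for time $2R^2/N\to0$. So there is a fixed compact set over which at least half of the points in each such cycle of this matrix lie. Since $\mathcal E$ is a union of cycles, Lemma~\ref{thin} gives $|\mathcal E|=o(N^{n-1})$. The same argument with \eqref{upper} gives $|\OO_d|=O(N^{n-1})$. As primitive covers are reduced, the theorem follows.
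\end{proof}

\begin{proof}[Proof of Theorem~\ref{slope}]
We have just seen that no proper affine invariant submanifold contains infinitely many $\OO_d$. By \cite[Theorem 2.3]{EMM}, the invariant probability measures on the corresponding closed $\SL(2,\RR)$-orbits converge to the Masur-Veech measure. By the Kontsevich-Forni formula, the sum of the Lyapunov exponents is the integral of a bounded continuous function, cf.\ \cite{FMZ}. So the sums $L_d$ for $Z_{\OO_d}$ converge to $L_\nu$.

Put $\kappa_\nu=\frac1{24}\sum_j\frac{d_j(d_j+4)}{d_j+2}$. On a rational tail of a degenerate cover, the Riemann-Hurwitz formula would give $\sum(a-2)=-2$, where $a$ runs over the ramification indices above two branch points. This is impossible if no index is $1$, cf.\ \cite[Lemma 3.5]{C}. The proof of \cite[Theorem 1.2]{C} then shows that the Hodge class $\lambda$ and the boundary class $\delta$ satisfy
$$ 12\deg\lambda=\deg\delta+6\kappa_\nu|\OO_d| $$
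on $\overline Z_{\OO_d}$. Since $Z_{\OO_d}$ has Euler characteristic $-|\OO_d|$, Kontsevich's formula reads $L_d=2\deg\lambda/|\OO_d|$. Therefore
$$ s(\overline Z_{\OO_d})=12-\frac{12\kappa_\nu}{L_d}\longrightarrow12-\frac{12\kappa_\nu}{L_\nu}. $$
The result follows from the identity $L_\nu=\kappa_\nu+c_\nu$ of \cite[Theorem 2]{EKZ}.
\end{proof}

\begin{remark}
Theorem~\ref{main} is not a complete classification. The natural stronger statement is that, for large $d$, every cover in $Cov_d^*({\bf c})$ outside finitely many proper affine invariant submanifolds lies in $\OO_d$. We do not prove this, and we obtain no rate for the error term. Lemma~\ref{good} shows that most surfaces are good, but it does not exclude a small orbit on which the area of every slit torus shares a large factor with the circumference of a parallel cylinder.
\end{remark}

\begin{thebibliography}{EMM}

\bibitem[BG]{BG} B. Bakker and S. Grushevsky, The asymptotic slopes of $\overline M_g$ and $\overline A_g$, arXiv:2612.02343.

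\bibitem[Ba]{Ba} D. Baraglia, Monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations, Math. Ann. 370 (2018).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, Kazhdan's property (T), Cambridge University Press, 2008.

\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Markoff triples and strong approximation, C. R. Math. Acad. Sci. Paris 354 (2016).

\bibitem[C]{C} D. Chen, Covers of the projective line and the moduli space of quadratic differentials, arXiv:1005.3120.

\bibitem[D]{D} E. Duryev, Teichm\"uller curves in genus two: square-tiled surfaces and modular curves, arXiv:1905.09312.

\bibitem[EKZ]{EKZ} A. Eskin, M. Kontsevich and A. Zorich, Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow, Publ. Math. IH\'ES 120 (2014).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, Isolation, equidistribution, and orbit closures for the $\SL(2,\RR)$ action on moduli space, Ann. of Math. 182 (2015).

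\bibitem[FMZ]{FMZ} G. Forni, C. Matheus and A. Zorich, Lyapunov spectrum of invariant subbundles of the Hodge bundle, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem[G]{G} R. Guti\'errez-Romo, Classification of Rauzy-Veech groups: proof of the Zorich conjecture, Invent. Math. 215 (2019).

\bibitem[HL]{HL} P. Hubert and S. Leli\`evre, Prime arithmetic Teichm\"uller discs in $\mathcal H(2)$, Israel J. Math. 151 (2006).

\bibitem[J]{J} W. A. M. Janssen, Skew-symmetric vanishing lattices and their monodromy groups, Math. Ann. 266 (1983), 115--133.

\bibitem[JM]{JM} L. Jeffreys and C. Matheus, Euler characteristics of $\SL(2,\ZZ)$-orbit graphs of origamis, arXiv:2602.21984.

\bibitem[L1]{L1} E. Lanneau, Hyperelliptic components of the moduli spaces of quadratic differentials with prescribed singularities, Comment. Math. Helv. 79 (2004).

\bibitem[L2]{L2} E. Lanneau, Connected components of the strata of the moduli spaces of quadratic differentials, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

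\bibitem[LN1]{LN1} E. Lanneau and D.-M. Nguyen, Teichm\"uller curves generated by Weierstrass Prym eigenforms in genus 3 and genus 4, J. Topol. 7 (2014).

\bibitem[LN2]{LN2} E. Lanneau and D.-M. Nguyen, Weierstrass Prym eigenforms in genus four, J. Inst. Math. Jussieu 19 (2020).

\bibitem[M]{M} C. T. McMullen, Teichm\"uller curves in genus two: discriminant and spin, Math. Ann. 333 (2005).

\bibitem[MW]{MW} Y. Minsky and B. Weiss, Nondivergence of horocyclic flows on moduli space, J. Reine Angew. Math. 552 (2002).

\bibitem[S]{S} J. Schmitt, Dimension theory of the moduli space of twisted $k$-differentials, Doc. Math. 23 (2018).

\end{thebibliography}

\end{document}
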